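\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}

\title{Orbifold Uniformization without Polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
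\tableofcontents

\begin{abstract}
Let $\cX$ be a smooth projective orbifold of dimension $n\ge2$, let $D$ be a simple normal crossing divisor, and let $E=\Omega^1_{\cX}(\log D)\oplus\cO_{\cX}$ be the canonical Higgs bundle. For root stacks, Jiang and Li proved that if $E$ is polystable and attains equality in the Bogomolov--Gieseker inequality, then $(\cX,D)$ is the toroidal compactification of a ball quotient. We remove the polystability hypothesis in two ways.

First, we classify the semistable equality case. It occurs exactly when $K_{\cX}+D$ is nef and $\cX\setminus D$ is finitely covered by a ball quotient, a Kuga family over a curve, or a torus bundle over an abelian variety. In particular, semistability suffices for ball uniformization unless $(K_{\cX}+D)^2$ is numerically zero. We prove the corresponding statement for all rational parabolic weights.

Second, we show that $(\cX,D)$ is the toroidal compactification of a ball quotient if and only if $K_{\cX}+D$ is big and $2(n+1)c_2=nc_1^2$ in rational cohomology. This criterion assumes neither stability, nor nefness, nor projectivity.
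\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.} Primary 32Q30; Secondary 14A20, 14D07, 14J60.

\medskip
\noindent\textbf{Keywords.} Semistable Higgs bundles, parabolic weights, ball quotients, Kuga families, Bogomolov--Gieseker equality.

\section{Introduction}

\subsection{Equality and converse statements}

Simpson \cite{Si88} derived the ball uniformization of a projective manifold from two properties of the Higgs bundle $\Omega^1\oplus\cO$: stability, and equality in the Bogomolov--Gieseker inequality. Deng and Cadorel \cite{DC} allowed a smooth logarithmic boundary. Jiang and Li \cite[Theorem~1.1]{JL} allowed normal crossings and compact orbifold divisors with standard weights. All these results assume polystability, although the inequality itself needs only semistability. We determine the whole equality case.

A \emph{log orbifold} $(\cX,D)$ consists of a connected smooth proper Deligne--Mumford stack over $\C$, of dimension $n\ge2$ and with trivial generic stabilizer, and a simple normal crossing divisor. We write $X$ for the coarse space and $U=\cX\setminus D$. The log orbifold is \emph{projective} if $X$ is. The log-root pairs of \cite{JL} are examples. Put
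\[
 \Omega=\Omega^1_{\cX}(\log D),\qquad K=\det\Omega,\qquad
 E=\Omega\oplus\cO,\qquad \theta(a,b)=(0,a),
\]
and let
\[
 \delta=2(n+1)c_2(\Omega)-n\,c_1(\Omega)^2=c_1(E)^2-2(n+1)\ch_2(E)\in H^4(X,\Q).
\]
The Bogomolov--Gieseker equality for a polarization $L$ is $\delta\cdot L^{n-2}=0$.

We call $(\cX,D)$ a \emph{toroidal ball quotient} if $D$ is smooth and there is an isomorphism $U\simeq[\bB^n/\Gamma]$, with $\Gamma\subset\PU(n,1)$ a lattice, which identifies $X$ with the toroidal compactification of $\bB^n/\Gamma$. For root stacks this is the conclusion of \cite[Theorem~1.1]{JL}.

A \emph{Kuga family} will mean a polarized abelian scheme of relative dimension $n-1$ over a hyperbolic algebraic curve, whose period map is $\tau\mapsto\tau\Id$ up to an automorphism of the Siegel space. These families are classified in \cite{VZ}. Examples are the fibre powers of a universal elliptic curve and the universal families over quaternionic Shimura curves.

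The proof of our first theorem has three steps. The Jordan--H\"older filtration of $E$ gives a submersive period map to a ball $\bB^r$, with $0\le r\le n$. An analysis of the cusps then shows that this map is a fibre bundle. Finally, for $0<r<n$ it descends to a family of abelian varieties, and the equality case of the Schwarz lemma forces $r=1$.

\begin{theorem}\label{thm:main}
For a projective log orbifold $(\cX,D)$ the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item For some ample $L$, the Higgs bundle $(E,\theta)$ is semistable and $\delta\cdot L^{n-2}=0$.
\item $(E,\theta)$ is semistable for every ample $L$, and $\delta=0$.
\item $K$ is nef, and some finite \'etale cover of $U$ is isomorphic, as an algebraic variety, to one of the following:
\begin{enumerate}[label=(\Roman*)]
\item a smooth finite-volume quotient of $\bB^n$;
\item a Kuga family;
\item a principal $(\C^*)^k$-bundle over an abelian variety of dimension $n-k$, with $0\le k\le n$.
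\end{enumerate}
\end{enumerate}
The numerical dimension of $K$ is $n$, $1$ and $0$ in the three cases. Case (I) occurs if and only if $K^2\cdot L^{n-2}\ne0$, and if and only if $(E,\theta)$ is polystable. In that case $(\cX,D)$ is a toroidal ball quotient.
\end{theorem}

Thus \cite[Theorem~1.1]{JL} is the polystable case for root stacks. It is not used in the proof.

\subsection{Arbitrary weights and a criterion without stability}

A \emph{weighted pair} is a smooth projective variety $X$ with a simple normal crossing $\Q$-divisor
\[
 \Delta=D^p+\sum_i a_iD_i^c,\qquad a_i=q_i/p_i\in(0,1),\qquad (p_i,q_i)=1,
\]
where $D^p$ is reduced. As in \cite{JL}, let $\cX$ be the root stack of orders $p_i$ along the $D_i^c$, and let $D$ be the preimage of $D^p$. In this setting $\Omega\subset\Omega^1_{\cX}(\log D)$ denotes the locally free subsheaf whose frame in the direction normal to $D_i^c=\{z=0\}$ is $z^{-a_i}dz$. We define $K$, $E$, $\theta$ and $\delta$ from $\Omega$ as before. Then $K$ is the pull-back of $K_X+\Delta$, and $E$ is the canonical parabolic Higgs bundle of \cite{JL}. For standard weights the two meanings of $\Omega$ agree.

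\begin{theorem}\label{thm:weights}
Let $(X,\Delta)$ be a weighted pair of dimension $n\ge2$. Suppose that $(E,\theta)$ is $L$-semistable and $\delta\cdot L^{n-2}=0$. Then $K_X+\Delta$ is nef of numerical dimension $0$, $1$ or $n$. If $(K_X+\Delta)^2\cdot L^{n-2}\ne0$, then $(E,\theta)$ is stable for every polarization, and there is an equivariant period map $\cP:\widetilde U\to\bB^n$ with $\cP^*\Omega^1_{\bB^n}=\Omega$.
\end{theorem}

For pairs of log general type, stability can be omitted altogether.

\begin{theorem}\label{thm:big}
\begin{enumerate}[label=(\arabic*)]
\item A log orbifold, projective or not, is a toroidal ball quotient if and only if $K$ is big and $\delta=0$.
\item For a weighted pair of dimension $n\ge2$, the Higgs bundle $(E,\theta)$ is polystable and satisfies the Bogomolov--Gieseker equality for some ample $L$ if and only if $K$ is big and $\delta=0$.
\end{enumerate}
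In both statements, the condition $\delta=0$ may be weakened to $\delta\cdot\Sigma\le0$ for every surface $\Sigma\subset X$.
\end{theorem}

\begin{remark}
The remaining hypotheses are needed. Cases (II) and (III) show that the condition $K^2\cdot L^{n-2}\ne0$ cannot be dropped.

For $n\ge3$, let $S$ be a minimal surface of general type with $c_1^2/c_2=2(n+1)/n$, which exists by \cite{So}. Its product with an abelian variety of dimension $n-2$ has $\delta=0$, and $K$ is nef of numerical dimension $2$. So semistability is needed in Theorem~\ref{thm:main}, and bigness is needed in Theorem~\ref{thm:big}.

Finally, let $X=S\times C$, with $S$ a compact ball quotient surface and $C$ a curve of genus at least two. Then $K_X$ is ample and $\delta\cdot(K_S+6K_C)=0$. So equality for a single polarization does not suffice in Theorem~\ref{thm:big}.

For non-standard weights we do not give a list of the pairs of numerical dimension $0$ or $1$.
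\end{remark}

\begin{remark}
Chowdhury, Costantini and Patel \cite{CCP} treat polystable Deligne--Mumford stacks with smooth boundary, and prove the converse for all lattices. The passage from root stacks to general orbifolds in case (I) is therefore essentially theirs.

Jahnke and Radloff \cite{JR} classified the projective manifolds carrying a projective structure. Their list consists of $\bP^n$ and, up to \'etale covers, the compact members of (I)--(III). No projective structure is given in our setting, and we allow boundary and stabilizers. Case (III) rests on a theorem of Druel and Lo Bianco \cite{DLB}. Our use of the Shafarevich map in the compact case follows an idea found in \cite{JR,IMM}. The exclusion of $2\le r<n$ is related to the Arakelov inequality of Viehweg and Zuo \cite{VZ2}.

The uniformization results of \cite{GKPT,CGG,Ca,Mu1} assume that $K$ is nef or ample. M\"uller \cite{Mu2} characterizes ball quotients among minimal varieties by their higher Chern numbers. When $K$ is only big, Zhang, Zhang and Zhang \cite{ZZZ} uniformize the canonical model, whereas Theorem~\ref{thm:big} identifies the given pair. Its proof adapts the method of \cite{GKPT,GT}, which deduces stability of $E$ from semistability of the cotangent sheaf.
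\end{remark}

\section{Orbifold and Parabolic Set-Up}

Sections 2--4 and 8 treat log orbifolds and weighted pairs together.

\subsection{Notation and covers}

In both settings $K$ is the pull-back of $K_X+\Delta$ for a log canonical pair $(X,\Delta)$, and $\lfloor\Delta\rfloor$ is the image of $D$. The pair $(X,\Delta-\varepsilon\lfloor\Delta\rfloor)$ is klt for small $\varepsilon>0$. We put
\[
 \lambda=\frac{c_1(K)}{n+1},\qquad dd^c=\frac{i}{2\pi}\partial\bar\partial.
\]
All curvature forms are multiplied by $i/2\pi$. A \emph{chart} is a small polydisc $V$, \'etale over $\cX$, on which $D=\{z_1\cdots z_k=0\}$. We write $V^*=V\setminus D$ and $t=-\log|z_1\cdots z_k|$.

An \emph{alteration} is a surjective generically finite morphism $g:Y\to\cX$ from a smooth projective variety such that $D_Y=g^{-1}(D)_{\rm red}$ has simple normal crossings. Alterations exist by Chow's lemma and resolution of singularities. We use the following standard facts.
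\begin{enumerate}[label=(C\arabic*)]
\item After a finite cover of $Y$, there is a line bundle $N$ with $N^{n+1}=g^*K$ \cite[\S4.1]{Laz}.
\item Every alteration is dominated by a \emph{Galois} one. This means that a finite group $G$ acts on $Y$ over $\cX$ and $Y/G\to X$ is birational. One takes an equivariant resolution of the Galois closure.
\item If $X$ is projective, a finite alteration exists. Indeed, the finite cover of Kresch and Vistoli \cite{KV} is a general complete intersection in a smooth fibration over $\cX$, so Bertini's theorem applies to the strata of $D$. By Kawamata's covering lemma \cite[\S4.1]{Laz}, we may also require $Y\setminus D_Y\to U$ to factor through a given finite \'etale cover.
\item For finite $g$, the Higgs bundle $E$ is $L$-semistable if and only if $g^*E$ is $g^*L$-semistable. This follows from uniqueness of the Harder--Narasimhan filtration on the Galois closure.
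\end{enumerate}

\begin{lemma}\label{lem:sub}
The non-zero saturated Higgs subsheaves of $E$ are the sheaves $F\oplus\cO$ with $F\subset\Omega$ saturated. In particular, $E$ is polystable only if it is stable. The same holds for $g^*E$.
\end{lemma}

\begin{proof}
If such a subsheaf contains $(a,b)$ with $a\ne0$, then it contains $(0,a(v))$ for every local logarithmic vector field $v$. So in all cases it meets $\cO$ non-trivially. Being saturated, it contains $\cO$.
\end{proof}

\subsection{Moderate metrics and harmonic bundles}

Let $H$ be a vector bundle on $\cX$, or on an alteration. A smooth metric on $H$ outside the boundary is \emph{moderate} if, in local holomorphic frames of $H$,
\begin{equation}\label{eq:mod}
 C_\varepsilon^{-1}e^{-\varepsilon t}\le h\le C_\varepsilon e^{\varepsilon t}
 \qquad\text{for every }\varepsilon>0.
\end{equation}
This expresses adaptedness to the trivial parabolic structure, and it is preserved by pull-back.

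We refer to the following removable singularity statements as (R). A holomorphic function on $V^*$ which is $O(e^{\varepsilon t})$ for every $\varepsilon>0$ extends to $V$. A plurisubharmonic function bounded above by $\varepsilon t+C_\varepsilon$ for every $\varepsilon>0$ extends as a plurisubharmonic function. Consequently, a holomorphic frame on $V^*$ in which a moderate metric still satisfies \eqref{eq:mod} extends to a frame on $V$. Also, a moderate flat metric on a line bundle extends smoothly.

Call a logarithmic Higgs bundle \emph{harmonic} if it has a moderate metric whose Hitchin--Simpson connection $\nabla_h+\theta+\theta^*$ is flat.

\begin{theorem}\label{thm:tools}
Let $(H,\theta)$ be a logarithmic Higgs bundle with nilpotent Higgs field on $(Y,D_Y)$, and let $A$ be ample.
\begin{enumerate}[label=(\arabic*)]
\item (Mochizuki \cite[Theorems~1.4 and~6.5]{Mo}.) $H$ is harmonic if and only if it is $A$-polystable and $c_1(H)A^{n-1}=\ch_2(H)A^{n-2}=0$. In the stable case the metric is unique up to a constant. Every stable $H$ satisfies the Bogomolov--Gieseker inequality.
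\item (Langer \cite[Theorem~2.1]{La}.) Suppose that $H$ is $A$-semistable and satisfies the Bogomolov--Gieseker equality. Then each quotient $H'$ of a filtration by saturated Higgs subsheaves of slope $\mu(H)$ is locally free, and
\[
 c(H')=\bigl(1+c_1(H)/\rk H\bigr)^{\rk H'}\quad\text{in }H^*(Y,\Q).
\]
\item (Simpson \cite{Si90}.) If $H$ is harmonic, its local monodromy is unipotent. This is a local statement, and it also holds on a chart.
\end{enumerate}
\end{theorem}

Langer states (2) for liftable pairs in characteristic $p\ge\rk H$. It passes to $\C$ by spreading out, because semistability is open.

\section{The Equality Case and the Period Map}

We give $\bB^r$ the metric $-\partial\bar\partial\log(1-|\xi|^2)$, and put $\eta_{\bB}=-dd^c\log(1-|\xi|^2)$. The ball $\bB^0$ is a point.

\begin{definition}\label{def:hyp}
A \emph{hyperbolic filtration of rank $r$} is a chain of subbundles
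\[
 F=F_0\subset F_1\subset\dots\subset F_l=\Omega,\qquad \rk F=r,
\]
with moderate metrics on $F$ and on the $Q_j=F_j/F_{j-1}$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item There are a representation $\rho:\pi_1^{\rm orb}(U)\to\PU(r,1)$ and a $\rho$-equivariant holomorphic map $\cP:\widetilde U\to\bB^r$ for which pull-back of one-forms is an isometry of $\cP^*\Omega^1_{\bB^r}$ onto $F$.
\item Each $Q_j$ has curvature $\eta\Id$, where $\eta=\cP^*\eta_{\bB}$.
\end{enumerate}
We write $Q=\Omega/F$ and $m=n-r$.
\end{definition}

Condition (i) is local on $U$, because $\cP$ is generically submersive and local holomorphic isometries of the ball extend. It implies that the curvature of $F$ on a unit vector $\phi$ is
\begin{equation}\label{eq:curv}
 \eta+\frac{i}{2\pi}\phi\wedge\bar\phi,\qquad\text{where }
 \eta=\frac{i}{2\pi}\sum_a\phi_a\wedge\bar\phi_a
\end{equation}
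for a unitary frame $(\phi_a)$ of $F$. Hence $\det F$ has curvature $(r+1)\eta$, and the induced metric $h_K$ on $K$ has curvature $(n+1)\eta$.

Condition (i) is equivalent to the Hitchin--Simpson connection of $(F\oplus\cO,h_F\oplus1)$ having curvature $\eta\Id$. Indeed, such a connection is projectively flat and preserves a form of signature $(r,1)$. The positive hyperplane $F$ then defines a period map with differential $\theta$, as in \cite[\S\S8--9]{Si88}.

\begin{proposition}\label{prop:structure}
The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item For some alteration $g$ and some ample $A$, the Higgs bundle $g^*E$ is $A$-semistable and $g^*\delta\cdot A^{n-2}=0$.
\item There is a hyperbolic filtration.
\end{enumerate}
Suppose these conditions hold, and let $r$ be the rank of the filtration. Then $\delta=0$, the class $\lambda$ is nef of numerical dimension $r$, and the $\Q$-twisted bundle $Q\langle-\lambda\rangle$ is numerically flat. For every alteration and every polarization, $g^*E$ is semistable, and it is stable if and only if $r=n$.
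\end{proposition}

\begin{proof}
\emph{Step 1: consequences of (2).} Take an alteration with a root $N$, and give $N$ the metric induced by $h_K$. It has curvature $\eta$. So $(F\oplus\cO)\otimes N^{-1}$ and the $Q_j\otimes N^{-1}$ are harmonic on $Y$.

By Theorem~\ref{thm:tools}, these bundles are polystable for every polarization and have trivial rational Chern classes. The $Q_j\otimes N^{-1}$ have zero Higgs field, so they are unitary flat on $Y$. This gives (1) and the assertions about $Q$ and semistability. It also gives $\delta=0$, because $g^*$ is injective on rational cohomology, and
\begin{equation}\label{eq:cF}
 c(F)=(1+\lambda)^{r+1},\qquad\text{hence}\qquad\lambda^{r+1}=0.
\end{equation}
If $r<n$, the subbundle $F\oplus\cO$ shows that $g^*E$ is not stable. If $r=n$, then $g^*E$ is stable by Lemma~\ref{lem:sub}.

By (R), the form $\eta$ extends to a closed positive current in the class $\lambda$. Its Lelong numbers vanish by \eqref{eq:mod}, so $\lambda$ is nef \cite{De}. For a K\"ahler form $\omega$ and a closed positive $(1,1)$-current $T$ on $Y$, we have
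\begin{equation}\label{eq:mass}
 [T]\cdot\lambda^k\cdot[\omega]^{n-k-1}\ \ge\ \int_{Y\setminus D_Y}T\wedge\eta^k\wedge\omega^{n-k-1}.
\end{equation}
To see this, write $\eta+\varepsilon\omega=\omega_\varepsilon+dd^c\varphi$ with $\omega_\varepsilon$ K\"ahler. Replace $\varphi$ by the bounded potential $\max(\varphi,-j)$, and let $j\to\infty$ and $\varepsilon\to0$. Taking $T=\eta$ gives $\lambda^r\ne0$. So the numerical dimension is $r$.

\emph{Step 2: the filtration on an alteration.} Assume (1). After a finite cover, $N$ exists. By Theorem~\ref{thm:tools}, the Jordan--H\"older factors of $g^*E\otimes N^{-1}$ are locally free and harmonic. Being an iterated extension of harmonic bundles is preserved by pull-back, and it implies (1) for every polarization. We may therefore assume that $g$ is Galois with group $G$, and that $A$ is $G$-invariant.

By Lemma~\ref{lem:sub}, two non-zero saturated Higgs subsheaves of slope $\mu(g^*E)$ have non-zero intersection. This intersection again has slope $\mu(g^*E)$. So there is a smallest such subsheaf $F\oplus\cO$, and it is stable. The quotient $g^*\Omega/F$ has zero Higgs field. Let $F_j/F_{j-1}$ be the largest polystable subsheaf of $g^*\Omega/F_{j-1}$ of the same slope. By Theorem~\ref{thm:tools}(2), the $F_j$ are subbundles with $c_1(F_j)=(\rk F_j+1)\lambda$. They are canonical, hence $G$-invariant.

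\emph{Step 3: invariant metrics.} Let $h$ be the harmonic metric on $(F\oplus\cO)\otimes N^{-1}$. For $|c|=1$, the automorphism $\operatorname{diag}(c,1)$ conjugates $\theta$ to $c\theta$, and these two fields have the same harmonic metrics. By uniqueness, $h$ is invariant under these automorphisms. So the two summands are orthogonal, and $h=(h_F\oplus1)\otimes h_N^{-1}$.

Flatness says that $h_N$ has curvature $\eta$ and that $h_F$ satisfies \eqref{eq:curv}. For $\gamma\in G$, the bundle $\gamma^*N\otimes N^{-1}$ is torsion, hence unitary flat. Uniqueness therefore gives $\gamma^*h_F=h_F$.

The bundle $Q_j\otimes N^{-1}$ is unitary flat on $Y$. Tensoring a flat metric with $h_N$ gives a moderate metric on $Q_j$ of curvature $\eta\Id$. All flat metrics on a holomorphic bundle over $Y$ have the same Chern connection. So the average of this metric over $G$ has the same curvature.

\emph{Step 4: descent.} Let $V$ be a chart, and put $Y_V=Y\times_{\cX}V$. Each $F_j$ defines a $G$-invariant map from $Y_V$ to a Grassmannian. Since $c_1(F_j)$ is a multiple of $\lambda$, this map contracts every curve in a fibre of $Y_V\to V$. The fibres of $Y_V/G\to V$ are connected, so the map factors through $V$. Hence the $F_j$ descend to subbundles of $\Omega$.

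Now let $V\subset U$. Let $h$ be the matrix of the metric on $F\oplus\bigoplus Q_j$ in a frame coming from $V$, and put $\alpha=h^{-1}\partial h$. Both descend outside an analytic subset of $V$, and $h^{\pm1}$ are locally bounded by properness. On $Y_V$ they satisfy
\[
 \partial h=h\alpha,\qquad \bar\partial\alpha=R(z,h),
\]
where $R$ is smooth, by \eqref{eq:curv} and the formula for the curvature of $Q_j$.

Push-forward of currents commutes with $\partial$ and $\bar\partial$, and it sends smooth forms to locally integrable ones. So both equations hold on $V$ in the sense of distributions. The second equation gives $\alpha\in W^{1,p}_{\rm loc}$ for all $p<\infty$. Since $h$ is Hermitian, the first gives $h\in W^{1,p}_{\rm loc}$. Iterating, we find that $h$ is smooth.

The descended metrics are moderate. They satisfy the curvature identities on a dense set, hence everywhere. This proves (2).
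\end{proof}

\section{Local Geometry of the Period Map}

\subsection{Normal form at the boundary}

For $r\ge1$ we use the Siegel model
\[
 \bB^r=\{(w,\zeta)\in\C\times\C^{r-1}:\ y:=\im w-|\zeta|^2>0\},\qquad \eta_{\bB}=-dd^c\log y.
\]
The form $d\log y$ has constant norm. The point at infinity determines $y$ up to a positive factor.

\begin{lemma}\label{lem:normal}
Let $\cP$ be a multivalued holomorphic map from $V^*$ to $\bB^r$ with unipotent monodromies $T_1,\dots,T_k$. If all $T_j$ are trivial, then $\cP$ extends to a map $V\to\bB^r$. Otherwise, in a suitable Siegel model, $T_j(w,\zeta)=(w+c_j,\zeta)$ with $c_j\ge0$, and
\[
 \cP=\Bigl(\sum_jc_j\tau_j+w_0,\ \zeta\Bigr),\qquad \tau_j=\frac{\log z_j}{2\pi i},
\]
with $w_0$ and $\zeta$ holomorphic on $V$.
\end{lemma}

\begin{proof}
The first assertion follows from Riemann's extension theorem and the maximum principle.

A non-trivial unipotent element has a unique fixed point on $\partial\bB^r$. The $T_j$ commute, so they all fix this point, which we put at infinity. They are then Heisenberg translations, acting on $\zeta$ by $\zeta\mapsto\zeta+b_j$.

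The Schwarz lemma for the upper half-plane gives $|\zeta|^2\le|w|=O(t)$ when the $\operatorname{Re}\tau_j$ are bounded. So the single-valued function $\zeta-\sum b_j\tau_j$ extends to $V$. Letting $\im\tau_j\to\infty$, the estimate $|\zeta|^2=O(t)$ forces $b_j=0$. Thus $T_j$ is a real translation in $w$, and $w-\sum c_j\tau_j$ extends in the same way. Finally, $\im w>0$ gives $c_j\ge0$.
\end{proof}

\subsection{A global height function}

\begin{proposition}\label{prop:cusp}
Suppose there is a hyperbolic filtration of rank $r\ge1$.
\begin{enumerate}[label=(\arabic*)]
\item At every point of $D$, the period map has the second form in Lemma~\ref{lem:normal}, with all $c_j>0$. The forms $dw,d\zeta$ are a frame of $F$ on $V$. If $r=n$, then $D$ is smooth.
\item The class $\lambda$ is numerically trivial on $D$.
\item Assume that $X$ is projective or that $r=n$. Then there is a continuous proper function $\psi\ge1$ on $U$, comparable to $t$ near $D$, such that the variation of $\log\psi$ along a path is at most a constant times the $\eta$-length of the path.
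\end{enumerate}
\end{proposition}

\begin{proof}
(1) The local monodromy is unipotent by Theorem~\ref{thm:tools}(3). Suppose that it is trivial around a component $D_1$. Near a general point of $D_1$ the map $\cP$ extends, and by (R) the differentials of its components form a frame of $F$. They have no poles. Hence $\eta|_{D_1}\ne0$, and the surjective residue map $\Omega|_{D_1}\to\cO_{D_1}$ factors through $Q$.

Since $Q\langle-\lambda\rangle$ is nef, we get $\lambda\cdot C\le0$ for every curve $C\subset D_1$. On the other hand, the metric on $\det F$ has plurisubharmonic weights on $\cX$, and these are smooth near the general point of $D_1$. Restricting to a general curve $C\subset D_1$ gives $(r+1)\lambda\cdot C>0$, a contradiction.

So all $c_j>0$, and $y$ is comparable to $t$. The Gram matrix of $dw,d\zeta$ and its inverse are bounded by powers of $y$. By (R), these forms are a frame of $F$ on $V$. Only $dw$ has residues, so $F=\Omega$ forces $k=1$.

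(2) On $V^*$ the metric $y^{-n-1}h_K$ is flat and moderate, so it extends smoothly. Near a component $D_j$, the function $y/c_j$ does not depend on any choice. Thus $(y/c_j)^{-n-1}h_K$ defines a flat metric on $K|_{D_j}$.

(3) If $D=\emptyset$, take $\psi=1$. Otherwise we must normalize the local functions $y$ consistently. If $r=n$, then $D$ is smooth and we require $c_1=1$.

Suppose that $X$ is projective. The divisor $\lfloor\Delta\rfloor$ with its different is a semi-log canonical pair, and its log canonical class is numerically trivial by (2). Gongyo \cite{Go} proved that such a class is torsion. So some power of $K|_D$ has a nowhere vanishing section $\sigma$.

For the flat metric on $K|_{D_j}$, the logarithm of the norm of $\sigma$ is pluriharmonic on $D_j$, hence constant. Therefore the norm of $\sigma$ for $y^{-n-1}h_K$ is constant on the connected set $D\cap V$. We scale $y$ so that this constant is $1$.

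The normalized germs glue to a function $y$ on a punctured neighbourhood of $D$. For large $y_0$, take $\psi=\max(y,y_0)$ near $D$, and $\psi=y_0$ elsewhere.
\end{proof}

\section{Global Geometry of the Period Map}\label{sec:global}

In this section $(\cX,D)$ is a log orbifold with a hyperbolic filtration of rank $r$. We assume that $X$ is projective unless $r=n$. The period map is now a submersion. Let $\Gamma$ be the image of $\rho$.

The bundle $(F\oplus\cO)\oplus\bigoplus Q_j$ has a connection of curvature $\eta\Id$. This gives a representation
\[
 \hat\rho:\pi_1^{\rm orb}(U)\longrightarrow\mathrm{PGL}_{n+1}(\C).
\]
It is injective on stabilizers, because they act faithfully on $\Omega_x$ and trivially on $\cO_x$. By Selberg's lemma there is a finite \'etale Galois cover $U'\to U$ on which $\rho$ and $\hat\rho$ have torsion-free images. Then $U'$ is a manifold. We put $\Gamma'=\rho(\pi_1(U'))$.

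\begin{lemma}\label{lem:bundle}
If $r\ge1$, then $\cP:\widetilde U\to\bB^r$ is a smooth fibre bundle with connected fibres.
\end{lemma}

\begin{proof}
Choose a smooth complement of $\ker d\cP$ on $U'$. Along a horizontal lift of a path of finite length, $\psi$ stays bounded. So the image of the lift in $U'$ stays in a compact set, where its speed is bounded. Lifts therefore exist for all time, and Ehresmann's argument shows that $\cP$ is a fibre bundle. The fibres are connected because the ball is simply connected.
\end{proof}

We call the images of the fibres in $U'$ the \emph{leaves}. The function $\psi$ is constant on them.

\subsection{The case of full rank}

\begin{proposition}\label{prop:ball}
If $r=n$, then $(\cX,D)$ is a toroidal ball quotient.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bundle}, $\cP$ is a biholomorphism. So $\rho$ is faithful, $\Gamma$ is discrete, and $U=[\bB^n/\Gamma]$. The volume is finite by \eqref{eq:mass}.

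Consider a chart at a point of $D=\{z_1=0\}$. The point at infinity is a cusp of $\Gamma$. Let $c\mathbb Z$ be the group of real translations in $w$ which belong to $\Gamma$. The toroidal compactification \cite{AMRT,Mok} is locally a finite quotient of a domain with coordinates $(e^{2\pi iw/c},\zeta)$.

By Proposition~\ref{prop:cusp}, $e^{2\pi iw/c}$ is a unit times a positive power of $z_1$, and $(z_1,\zeta)$ are coordinates on $V$. So the identification of the open parts extends to a holomorphic map from $X$ to the toroidal compactification, and this map has finite fibres. It is bimeromorphic with normal target, hence an isomorphism.
\end{proof}

\subsection{The case of intermediate rank}

\begin{lemma}\label{lem:discrete}
If $1\le r<n$, then $\Gamma$ is discrete.
\end{lemma}

\begin{proof}
We first show that $\Gamma$ is Zariski dense in $\PU(r,1)$. Suppose not. If its Zariski closure has a non-trivial unipotent radical, then $\Gamma$ fixes a boundary point. If the closure is reductive, then $\Gamma$ preserves a proper totally geodesic submanifold, by the Karpelevich--Mostow theorem.

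In the first case, put the fixed point at infinity. Then $-d^c\log y$ descends to a primitive of $\eta$ on $U$ which is bounded with respect to $\eta$. Restrict it to a general algebraic curve. Small circles around the punctures have $\eta$-length tending to zero, by the Schwarz lemma. Stokes' theorem then gives $\eta=0$ on this curve, which is absurd.

In the second case, the distance from $\cP$ to the submanifold is a plurisubharmonic function on $U$. It is $O(\log t)$ near $D$, by the Schwarz lemma. By (R) it is constant. This is impossible, because $\cP$ is open.

So the Lie algebra of $\overline\Gamma$ is an ideal, and $\Gamma$ is discrete or dense. Suppose that it is dense. Then every leaf is dense in $U'$, by Lemma~\ref{lem:bundle}. If $D\ne\emptyset$, this is impossible, because $\psi$ is non-constant.

If $D=\emptyset$, then $U'$ is projective. By \cite[Th\'eor\`eme~1]{CCE}, a representation with torsion-free image which is Zariski dense in a semisimple group factors through a smooth model of its Shafarevich variety, and this variety is of general type. Let $d$ be its dimension for $\rho|_{\pi_1(U')}$. Its canonical bundle gives a line bundle $M\subset\Omega^d_{U'}$ with $\kappa(M)\ge d$.

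The bundles $F$ and $Q_j$ are Griffiths semipositive, so $\Omega^d_{U'}$ is nef. Hence $\det\Omega^d_{U'}\otimes M^{-1}$ is pseudoeffective. Monotonicity of the numerical dimension \cite[Chapter~V]{Na} gives $d\le r$.

The period map is single-valued, hence constant, on a general fibre of the Shafarevich map. This fibre has dimension at least $n-r$. It is therefore a compact leaf, which contradicts density.
\end{proof}

\begin{proposition}\label{prop:kuga}
If $1\le r<n$, then $r=1$. Moreover, a finite \'etale cover of $U'$ is a Kuga family whose fibres cover the leaves.
\end{proposition}

\begin{proof}
\emph{The fibres.} The period map descends to a fibre bundle $f:U'\to B=\bB^r/\Gamma'$. Its fibres are closed and lie in level sets of $\psi$, so $f$ is proper.

On a fibre $A$ we have $\Omega^1_A=Q|_A$, and the $Q_j|_A$ are unitary flat. So the real Chern classes of $A$ vanish. By the theorems of Yau and Bieberbach, $A$ is a flat K\"ahler manifold with finite holonomy. In particular $\Omega^1_A$ is polystable, so it is isomorphic to $\bigoplus Q_j|_A$. The holonomy group is then isomorphic to $\hat\rho(\pi_1(A))$, which is torsion-free. Thus $A$ is an abelian variety.

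\emph{Comparison with the Hodge metric.} Let $\cH=f_*\Omega^1_{U'/B}$, so that $f^*\cH=Q$. The metric on $\det Q$ is flat along the fibres. It therefore descends to a metric $|\cdot|_0$ on $\det\cH$, of curvature $m\eta$. For a local generator $\sigma$ of $\det\cH$, put
\[
 e^{u(b)}=|\sigma|_0^{-2}\int_{f^{-1}(b)}i^{m^2}\sigma\wedge\bar\sigma .
\]
The function $u\circ f$ is canonical, so it descends to $U$. We denote it again by $u$.

Let $Z$ be the period map of $f$, from $\bB^r$ to the Siegel disc of symmetric $m\times m$ matrices of operator norm less than $1$. The Hodge metric on $\det\cH$ has curvature $-dd^c\log\det(1-Z\bar Z)$. Move a given point and its image to the origins. At that point, up to a positive constant,
\begin{equation}\label{eq:schwarz}
 dd^cu(v,\bar v)=m|v|^2-\operatorname{tr}\bigl(dZ(v)\,dZ(v)^*\bigr).
\end{equation}
By the Schwarz lemma, $dZ(v)$ has operator norm at most $|v|$. So $u$ is plurisubharmonic.

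\emph{The function $u$ is constant.} Let $\omega$ be an orbifold K\"ahler form on $\cX$. Let $\mu$ be the volume form on $U$ defined by $h_K$. On $U'$ we have $f_*\mu=Ce^u\eta^r$, and the $\omega$-volume of the fibres is constant. Since $\psi$ is constant on the fibres,
\[
 \int_Ue^{u-\varepsilon\psi}\eta^r\wedge\omega^m=C'\int_Ue^{-\varepsilon\psi}\mu .
\]
The right side is finite for every $\varepsilon>0$, because $h_K$ is moderate on $K_{\cX}+D$.

Consider a smooth point of $D=\{z_1=0\}$. By Proposition~\ref{prop:cusp}, the holomorphic form $z_1\,dw\wedge d\zeta_1\wedge\dots\wedge d\zeta_{r-1}$ does not vanish there. So $\eta^r\wedge\omega^m$ dominates a positive multiple of $|z_1|^{-2}t^{-r-1}dV$. Hence $e^u|z_1|^{\varepsilon-2}$ is locally integrable for every $\varepsilon>0$.

Apply the submean inequality on polydiscs of radius $|z_1|/2$ in the first variable and of fixed radius in the others. This gives $u\le\varepsilon t+C_\varepsilon$. By (R), $u$ extends across the smooth part of $D$. It then extends across the remaining set, which has codimension at least two. Since $\cX$ is compact, $u$ is constant.

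\emph{Conclusion.} By \eqref{eq:schwarz}, the matrix $dZ(v)/|v|$ is unitary for every $v\ne0$. So $\det dZ(v)$ is a homogeneous polynomial of degree $m\ge1$ on $\C^r$ with no non-trivial zero. This forces $r=1$.

Equality in the Schwarz lemma gives $Z(\xi)=\xi Z_1$ with $Z_1$ symmetric and unitary. This map is equivalent to $\xi\mapsto\xi\Id$. The curve $B$ has finite area by \eqref{eq:mass}, so it is algebraic. By Borel's extension theorem, $f$ is algebraic.

Finally, $U'$ is a torsor under an abelian scheme over $B$. A multisection $\Sigma$ of degree $d$ gives a finite \'etale map $x\mapsto d\,[x]-[\Sigma_{f(x)}]$ to that scheme. The preimage of the zero section is an \'etale multisection. After base change to one of its components, $f$ has a section and is a Kuga family.
\end{proof}

\subsection{The flat case}

We use the following theorem of Druel and Lo Bianco \cite{DLB}. A projective simple normal crossing pair with numerically flat logarithmic tangent bundle is a locally trivial bundle of smooth toric pairs over a finite \'etale quotient of an abelian variety.

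\begin{proposition}\label{prop:flat}
If $r=0$, then a finite \'etale cover of $U$ is of type (III).
\end{proposition}

\begin{proof}
The metrics on the $Q_j$ are flat. Their local monodromy around $D$ is unitary and unipotent, hence trivial. By (R), the $Q_j$ are unitary flat on all of $\cX$. By Selberg's lemma, after a finite \'etale cover of $\cX$ every stabilizer acts trivially on $\Omega_x$.

In linearizing coordinates, a stabilizer then multiplies $z_1,\dots,z_k$ by roots of unity and fixes the other coordinates. So $U$ is a smooth variety and $U\subset X$ is a toroidal embedding. The bundle $\Omega$ descends to its sheaf of logarithmic forms.

A projective toroidal resolution \cite{KKMS} leaves $U$ unchanged. Its logarithmic cotangent bundle is the pull-back of $\Omega$, hence numerically flat. So the theorem of Druel and Lo Bianco applies. The automorphism group of a toric pair is a finite extension of its torus. After a further finite \'etale cover, the base is therefore an abelian variety and $U$ is a principal torus bundle. The identification is algebraic by GAGA on the compactification.
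\end{proof}

\section{The Converse}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (C3), (C4) and Proposition~\ref{prop:structure}, conditions (a) and (b) are both equivalent to the existence of a hyperbolic filtration. Propositions~\ref{prop:ball}, \ref{prop:kuga} and~\ref{prop:flat} then give (c), with $r=n$, $1$ and $0$ respectively. Among these values, $r=n$ is equivalent to $K^2\cdot L^{n-2}\ne0$. It is also equivalent to polystability, by Lemma~\ref{lem:sub} and Proposition~\ref{prop:structure}.

It remains to show that each case of (c) implies (a), with the stated numerical dimension. Let $U'\to U$ be the given cover.

\emph{A model compactification.} After a further finite \'etale cover, $U'$ has a projective simple normal crossing compactification $(X_0,D_0)$, with a morphism $f_0:X_0\to W$ and an exact sequence
\begin{equation}\label{eq:model}
 0\longrightarrow f_0^*A_1\longrightarrow\Omega_0:=\Omega^1_{X_0}(\log D_0)\longrightarrow f_0^*A_2\longrightarrow0,
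\end{equation}
as follows.

In case (I), take the lattice neat. Let $X_0=W$ be the toroidal compactification, with $A_1=\Omega_0$ and $A_2=0$.

In case (II), let $W$ be the completed base curve, $A_1$ its logarithmic cotangent bundle, and $A_2$ the extended Hodge bundle. If the base is compact, take $X_0=U'$. Otherwise, by \cite[Theorem~0.2]{VZ}, the family is isogenous after a finite \'etale base change to a fibre power of a modular elliptic family with semistable reduction. We replace $U'$ by this fibre power, and let $X_0$ be a toroidal resolution of the fibre power of the semistable model.

In case (III), let $X_0$ be the associated $(\bP^1)^k$-bundle over the abelian variety $W$. Then $A_1$ and $A_2$ are trivial.

In the three cases, $\det\Omega_0$ is nef of numerical dimension $n$, $1$ and $0$.

\emph{Comparison in codimension one.} Let $X'$ be the normalization of $X$ in $U'$, and put $D'=X'\setminus U'$. The divisor $K_{X'}+D'$ is the pull-back of $K_X+\Delta$. So $(X',D')$ and $(X_0,D_0)$ are log canonical compactifications of $U'$ with nef log canonical divisors. By the negativity lemma they are crepant.

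Outside codimension two, $X'\dashrightarrow X_0$ is a morphism of log smooth pairs. By crepancy, its logarithmic differential has invertible determinant. Choose a finite alteration $g:Y\to\cX$, with a root $N$, which factors through $U'$ over $U$. Ramification along the boundary does not change logarithmic forms in codimension one. Hence $g^*\Omega$ and the pull-back of $\Omega_0$ agree outside a subset of $Y$ of codimension two.

\emph{Comparison everywhere.} The rational map $f:Y\dashrightarrow W$ is a morphism. In case (III) this holds because $W$ is abelian. In cases (I) and (II) the local monodromies are unipotent, and Lemma~\ref{lem:normal} shows that the toroidal coordinates extend.

Choose a smooth birational model $\beta:\widetilde Y\to Y$ which maps to $X_0$. Since $R\beta_*\cO=\cO$, pull-back by $\beta$ is bijective on $\operatorname{Ext}^1(f^*A_2,f^*A_1)$. So the pull-back of \eqref{eq:model} to $\widetilde Y$ comes from an extension of vector bundles on $Y$. Its middle term agrees with $g^*\Omega$ in codimension one, hence everywhere. We obtain
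\[
 0\longrightarrow f^*A_1\longrightarrow g^*\Omega\longrightarrow f^*A_2\longrightarrow0.
\]

In case (III), $g^*E$ is an iterated extension of trivial line bundles. In cases (I) and (II), the invariant metric on $A_1$ and the Hodge metric on $A_2$ are moderate, and the latter has curvature $\eta\Id$. As in Step~1 of Proposition~\ref{prop:structure}, the bundles $(f^*A_1\oplus\cO)\otimes N^{-1}$ and $f^*A_2\otimes N^{-1}$ are harmonic. In all cases $g^*E$ is semistable and $g^*\delta=0$. This proves (a).
\end{proof}

\section{Arbitrary Rational Weights}

In this section $(X,\Delta)$ is a weighted pair with a hyperbolic filtration of rank $r$, where $1\le r<n$. We put $X^o=X\setminus D^p$. The period map may now be branched, so Section~\ref{sec:global} does not apply directly. We argue by restriction to the compact divisors.

\subsection{Vertical and horizontal components}

Let $S=\{z=0\}$ be a component of $D^c$, of weight $a=q/p$. Over $S$, the group $\mu_p$ splits $\Omega$ as $M\oplus\Omega_S$. Here $M$ is spanned by $z^{-a}dz$ and carries a non-trivial character. The invariant part $\Omega_S$ is the bundle $\Omega$ of the weighted pair $(S,(\Delta-aS)|_S)$. The bundles $F$ and $Q_j$ split accordingly, and these splittings are orthogonal.

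Call $S$ \emph{vertical} if $M\subset F$, and \emph{horizontal} otherwise.

\begin{lemma}\label{lem:restrict}
The weighted pair $S$ has a hyperbolic filtration. Its rank is $r$ if $S$ is horizontal and $r-1$ if $S$ is vertical. In both cases,
\begin{equation}\label{eq:normal}
 (1-a)S|_S\equiv-\lambda|_S .
\end{equation}
\end{lemma}

\begin{proof}
Take the invariant parts of the $F_j$ with the induced metrics. If $S$ is horizontal, then $\mu_p$ acts trivially on $F$ and hence on the ball. We restrict $\cP$ to $S$. In this case $M$ is an orthogonal summand of some $Q_j$.

If $S$ is vertical, then $\mu_p$ acts on the ball by complex reflections. So $\cP$ maps $S$ locally into the mirror $\bB^{r-1}$, and $M$ is the pull-back of the conormal bundle of the mirror.

In both cases the conditions of Definition~\ref{def:hyp} hold on $S$, and $M$ has a moderate metric of curvature $\eta$. By (R), $M^{n+1}\otimes K^{-1}$ is flat. Since $c_1(M)=-(1-a)S|_S$, this proves \eqref{eq:normal}.
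\end{proof}

\begin{lemma}\label{lem:novertical}
If $r=1$, there is no vertical component.
\end{lemma}

\begin{proof}
Suppose that $S$ is vertical. Then $\lambda|_S\equiv0$. By \eqref{eq:cF} and \eqref{eq:normal}, we have $\lambda^2=\lambda\cdot S=S^2=0$ in cohomology.

Lower the weight of $S$ by a small rational $\varepsilon>0$. This changes $c_1(\Omega)$ to $(n+1)\lambda-\varepsilon S$, which has square zero. It changes $\ch_2(\Omega)$ by a multiple of $S^2$. So $\delta$ remains zero.

We claim that $E$ becomes stable. Consider a saturated subsheaf $F'\oplus\cO$ with $\rk F'=k<n$. If its original slope was smaller than $\mu(E)$, it remains smaller. Indeed, the original slopes form a discrete set, and they change by $O(\varepsilon)$ uniformly.

If its original slope was $\mu(E)$, then its intersection with $F\oplus\cO$ also had this slope. As $\mu(\cO)=0<\mu(E)$, we get $F'\supset F$, so $F'$ contains $M$ along $S$. Its slope therefore drops by $\varepsilon S\cdot L^{n-1}/(k+1)$. The slope of $E$ drops only by $\varepsilon S\cdot L^{n-1}/(n+1)$. This proves the claim.

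By Proposition~\ref{prop:structure}, the new log canonical class has numerical dimension $n\ge2$. But its square is zero, a contradiction.
\end{proof}

\subsection{The foliation on the coarse space}

At each point, the image of $\Omega^1_X(\log D^p)$ in the fibre of $\Omega$ is the part fixed by the stabilizer. Away from the horizontal components, stabilizers act trivially on $Q$. There $Q$ is a quotient bundle of $\Omega^1_X(\log D^p)$, and $Q^*$ defines a foliation $\cF$ which is regular on $X^o$. The vertical components are invariant, and $\psi$ is constant on leaves.

Suppose that $Q$ has rank one. Then the horizontal components are disjoint, since they give different characters in $Q$. Along a horizontal component $\{z=0\}$, the bundle $Q$ is generated by $z^{-a}dz$, and its invariant sections are the multiples of $dz$. So $\cF$ is regular there too, and it is transverse to the component. Its cotangent line bundle, a quotient of $\Omega^1_X(\log D^p)$, has class
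\begin{equation}\label{eq:KF}
 K_{\cF}\equiv\lambda-\Delta^h,
\end{equation}
where $\Delta^h$ is the horizontal part of $\sum a_iD_i^c$.

The next lemma adapts Pereira's global stability theorem \cite{Pe} to our non-compact setting.

\begin{lemma}\label{lem:reeb}
Suppose that $\cF$ is regular on $X^o$ and has a compact leaf with finite holonomy. Then all leaves in $X^o$ are compact with finite holonomy, and they belong to one algebraic family.
\end{lemma}

\begin{proof}
By Reeb stability, compact leaves fill an open set. So there is an irreducible closed subvariety of the Chow variety whose members cover $X$ and in which compact leaves are Zariski dense. Its general member is connected, misses $D^p$ and is tangent to $\cF$. It therefore lies in a level set of $\psi$.

By continuity, every member which meets $X^o$ lies in a level set of $\psi$ and is supported on one leaf. So all leaves are compact and have bounded volume. By Epstein's theorem \cite{Ep}, their holonomy groups are finite.
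\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
By Proposition~\ref{prop:structure}, it suffices to exclude hyperbolic filtrations with $2\le r<n$. Take a counterexample of least dimension. By Proposition~\ref{prop:kuga}, we have $D^c\ne\emptyset$.

\emph{Case 1: there is a horizontal component $S$.} By Lemma~\ref{lem:restrict} and minimality, $r=n-1$. So $Q$ has rank one, $\lambda^n=0$ and $\lambda^{n-1}\cdot S>0$. By \eqref{eq:KF}, we have $K_{\cF}\cdot A^{n-1}<0$ for ample $A$ close to $\lambda$.

By the Bogomolov--McQuillan theorem \cite{BM}, the general leaf is a rational curve. It lies in a level set of $\psi$, so it is a compact leaf isomorphic to $\bP^1$. By Lemma~\ref{lem:reeb} and Reeb stability, $\cF$ is a $\bP^1$-fibration on $X^o$.

By \eqref{eq:KF}, the divisor $\Delta^h$ has degree $2$ on the leaves. Its coefficients are less than $1$, so its support meets each leaf in $d\ge3$ distinct points. For $x\in S\cap X^o$, let $x,x_2,\dots,x_d$ be these points on the leaf through $x$. For $j\ne k$, let $s_{jk}$ be the coordinate on the leaf with values $0,1,\infty$ at $x,x_j,x_k$.

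The product $\prod_{j\ne k}ds_{jk}(x)$ is a nowhere vanishing algebraic section of a power of the conormal bundle of $S\cap X^o$. So $S|_S$ is $\Q$-linearly equivalent to a divisor supported on $D^p$. Since $n\ge3$ and $\lambda|_{D^p}\equiv0$, equation \eqref{eq:normal} gives
\[
 \lambda^{n-1}\cdot S=-(1-a)\lambda^{n-2}\cdot S^2=0,
\]
a contradiction.

\emph{Case 2: all components are vertical.} Let $S$ be one of them. By Lemma~\ref{lem:restrict} and minimality, $r=2$. An intersection of $S$ with another compact component would be vertical in $S$, so there is none by Lemma~\ref{lem:novertical}. By Proposition~\ref{prop:kuga}, $S\cap X^o$ is finitely covered by a Kuga family whose fibres cover leaves of $\cF$.

We show that these leaves have finite holonomy. Choose linear coordinates $(\xi_1,\xi_2)$ on $\bB^2$ in which the mirror is $\xi_1=0$. By equivariance, $\xi_1\circ\cP$ is $z^{1-a}$ times a holomorphic function on $X$. This function is a unit, because $d\xi_1$ belongs to a frame of $F$. After changing $z$, we have $\cP=(z^{1-a},\xi_2)$, and $(z,\xi_2)$ are transverse coordinates for $\cF$.

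Holonomy along a fibre $A$ of the Kuga family is induced by isometries which fix the mirror pointwise. So it has the form $(z,\xi_2)\mapsto(\chi z,\xi_2)$, with $\chi$ a unitary character of $\pi_1(A)$. This formula shows that $\chi$ is locally constant in the family, hence invariant under its monodromy.

The Kodaira--Spencer map of a Kuga family is an isomorphism. By the theorem of the fixed part, $H^1(A,\Q)$ has no non-zero invariants. So the coinvariants of $H_1(A,\mathbb Z)$ are finite, and $\chi$ has finite order.

Lemma~\ref{lem:reeb} now applies. By Reeb stability and connectedness, every leaf has a saturated neighbourhood with a finite \'etale cover which is a smooth family of abelian varieties. Identify their Lie algebras with $H^1(\cO)$ by contraction with an ample class of $X$. The Kodaira--Spencer maps then glue to an algebraic morphism
\[
 \kappa:Q\otimes Q\longrightarrow N^*_{\cF}\subset F
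\]
over $U$. It is non-zero, because the leaves in $S$ vary in moduli.

Choose $(j,k)$ minimal such that $\kappa$ is non-zero on $F_j/F\otimes F_k/F$. Then $\kappa$ induces a non-zero map $s:Q_j\otimes Q_k\to F$ over $U$. The source has curvature $2\eta\Id$, so \eqref{eq:curv} gives
\[
 dd^c\log|s|^2\ \ge\ \eta-\vartheta\ \ge\ 0 .
\]
Here $\vartheta=\frac{i}{2\pi}|s|^{-2}\sum s(e_b)\wedge\overline{s(e_b)}$ for a unitary frame $(e_b)$ of the source. Since $r=2$, we have $\vartheta\wedge\eta=\frac12\eta^2$.

Pull back to an alteration. The map $s$ is rational and the metrics are moderate. So for large $C$, the current $T=dd^c\log|s|^2+C[D_Y]$ is positive. By Proposition~\ref{prop:cusp}(2) and \eqref{eq:mass},
\[
 0=[T]\cdot\lambda\cdot[\omega]^{n-2}\ \ge\ \frac12\int\eta^2\wedge\omega^{n-2}\ >\ 0 .
\]
This contradiction completes the proof.
\end{proof}

\section{Uniformization without Stability}

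We return to both settings, and we do not assume that a log orbifold is projective. We use the following theorem of Guenancia and Taji \cite[Theorem~C]{GT}. If a projective log canonical pair has nef and big log canonical divisor, then its orbifold cotangent sheaf is semistable with respect to that divisor.

\begin{proposition}\label{prop:stable}
If $K$ is big, there are an alteration $g:Y\to\cX$ and an ample class $A$ such that $g^*E$ is $A$-stable.
\end{proposition}

\begin{proof}
\emph{A minimal model.} Put $S=\lfloor\Delta\rfloor$. Choose a small rational $\varepsilon>0$ such that $K_X+\Delta-(n+2)\varepsilon S$ is big, and put $\Delta_\varepsilon=\Delta-\varepsilon S$.

Take a projective log resolution of the klt pair $(X,\Delta_\varepsilon)$. Give its exceptional divisors a coefficient less than but close to $1$. The resulting pair is klt and of log general type, and all exceptional divisors lie in the stable base locus of its log canonical divisor.

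By \cite{BCHM} this pair has a minimal model $X_1$, on which these divisors are contracted. We obtain a birational map $\phi:X\dashrightarrow X_1$ whose inverse contracts no divisor. The divisor $P=K_{X_1}+\phi_*\Delta_\varepsilon$ is nef and big. Put
\[
 v=P^n>0,\qquad e=\varepsilon\,\phi_*S\cdot P^{n-1}\ge0 .
\]
Since $P-(n+1)\varepsilon\phi_*S$ is $\Q$-effective, we have $(n+1)e\le v$.

\emph{A uniform gap.} Choose an alteration $Y$ with a morphism $\beta:Y\to X_1$ which factors through a cover adapted to $\phi_*\Delta_\varepsilon$. Measure degrees on $Y$ by $(\beta^*P)^{n-1}/\deg\beta$. Divisors contracted by $\beta$ have degree zero. So degrees may be computed over an open subset of $X_1$ with complement of codimension at least two, on which $\phi^{-1}$ is an isomorphism.

Over this set, the pulled-back orbifold cotangent sheaf of $(X_1,\phi_*\Delta_\varepsilon)$ is a subsheaf of $g^*\Omega$ of full rank. It is semistable of degree $v$, whereas $g^*\Omega$ has degree $v+e$. Hence a subsheaf $F\subset g^*\Omega$ of rank $k<n$ has degree at most $kv/n+e$. It follows that
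\[
 \mu(g^*E)-\mu(F\oplus\cO)\ \ge\ \frac{v+e}{n+1}-\frac{kv/n+e}{k+1}
 =\frac{(n-k)(v/n-e)}{(n+1)(k+1)}\ \ge\ \frac{v}{n^2(n+1)^2}.
\]

\emph{Perturbation.} Let $H$ be ample on $Y$, and embed $g^*\Omega$ in a direct sum of copies of a power of $H$. This shows that the numbers $c_1(F)\cdot(\beta^*P)^j\cdot H^{n-1-j}$ are bounded above independently of $F$. The strict slope inequality therefore persists for $A=\beta^*P+sH$, with $s>0$ small and rational. By Lemma~\ref{lem:sub}, $g^*E$ is $A$-stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Suppose that $K$ is big and that $\delta$ is non-positive on surfaces. Choose $g$ and $A$ as in Proposition~\ref{prop:stable}. The Bogomolov--Gieseker inequality gives $g^*\delta\cdot A^{n-2}\ge0$. A multiple of $A^{n-2}$ is the class of a surface, so equality holds.

By Proposition~\ref{prop:structure} there is a hyperbolic filtration. Its rank is $n$, because $g^*E$ is stable. For a log orbifold, Proposition~\ref{prop:ball} shows that it is a toroidal ball quotient. For a weighted pair, Proposition~\ref{prop:structure} applied to a finite alteration shows that $E$ is stable and $\delta=0$.

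Conversely, a toroidal ball quotient is projective and has nef $K$, as one sees on the compactification of a neat cover. So it falls under case (I) of Theorem~\ref{thm:main}. A polystable weighted pair satisfying the equality has a hyperbolic filtration of rank $n$, by Lemma~\ref{lem:sub} and Proposition~\ref{prop:structure}. In both cases $K$ is big and $\delta=0$.
\end{proof}

\end{document}
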